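\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[Plurality is Stablest for Any Number of Candidates]{Plurality is Stablest for Any Number of Candidates\\ and Small Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Plurality is Stablest and Standard Simplex Conjectures for every number $k\geq3$ of candidates, for correlations $-c(k\log^{3}k)^{-1/2}\leq\rho\leq c(k\log^{2}k)^{-1}$, where $c>0$ is an absolute constant. To our knowledge, no nonzero correlation had been settled for any $k\geq4$. For large $k$ this interval contains the whole negative range $[-1/(k-1),0)$ of the discrete conjecture. So, under the Unique Games Conjecture, the Frieze-Jerrum algorithm for MAX-$k$-CUT is optimal for all sufficiently large $k$. The main new tool is a sharp inequality for the first moments of a Gaussian partition with prescribed measures.

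For three candidates we also prove both conjectures for $0<\rho\leq1/2$. The best previous range of positive correlations was $0<\rho\leq2/5$. The conjectures remain open in full generality.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose the votes in an election are independent and uniformly random, and each is then corrupted independently. The noise stability of a voting method is the probability that the winner does not change. For two candidates, the Majority is Stablest Theorem of Mossel, O'Donnell and Oleszkiewicz \cite{MOO} says that majority is asymptotically the most stable balanced method with small influences. Its proof uses an invariance principle to pass to Gaussian space, where Borell \cite{Bor85} had shown that half spaces are optimal. By work of Khot, Kindler, Mossel and O'Donnell \cite{KKMO}, the theorem implies that the Goemans-Williamson algorithm for MAX-CUT is optimal under the Unique Games Conjecture.

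\subsection{From Three Sets to Many}

For $k\geq3$ candidates, the Plurality is Stablest Conjecture \cite{KKMO} predicts that plurality takes the place of majority. Isaksson and Mossel \cite{IM} reduced it to a statement about Gaussian partitions, the Standard Simplex Conjecture. They showed that its negative correlation case would make the Frieze-Jerrum algorithm \cite{FJ} optimal for MAX-$k$-CUT, the problem of splitting a weighted graph into $k$ parts with the largest weight between parts. Unlike Borell's inequality, the Standard Simplex Conjecture fails for unequal prescribed measures \cite{HMN}.

Progress at fixed correlation $\rho$ has been confined to $k=3$. Heilman \cite{H14} and Heilman and Tarter \cite{HT} treated very small $\rho>0$. Heilman then obtained $-1/43<\rho<1/10$ in \cite{H23}, and $-1/2\leq\rho\leq2/5$ in \cite{H26}, which gives sharp hardness for MAX-3-CUT. The last two proofs rearrange sets on circles, a step with no known analogue for $k\geq4$. The cases $k\geq4$ are listed as open in \cite{H26,H26b}.

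\subsection{Some Notation}

Let $\Delta_{k}=\{a\in[0,1]^{k}\colon\sum_{i}a_{i}=1\}$, let $\one$ be an all ones vector, and let $P$ be the orthogonal projection of $\R^{k}$ onto $V=\one^{\perp}$. We write $\|\cdot\|$ for Euclidean and Hilbert-Schmidt norms, and $\varphi,\Phi$ for the standard Gaussian density and distribution function. Unless stated otherwise, $\E$ averages over a standard Gaussian vector $x$. We put $(f,g)=\E\langle f,g\rangle$ and $\|f\|_{2}^{2}=(f,f)$.

Let $\Pi_{d}$ be the projection onto Hermite polynomials of degree $d$, and let $T_{\rho}=\sum_{d\geq0}\rho^{d}\Pi_{d}$ be the Ornstein-Uhlenbeck operator. The \textbf{noise stability} of a measurable $f\colon\R^{n}\to\Delta_{k}$ is
$$S_{\rho}(f)=(f,T_{\rho}f)=\sum_{d\geq0}\rho^{d}W_{d}(f),\qquad W_{d}(f)=\|\Pi_{d}f\|_{2}^{2}.$$
Partitions correspond to $f$ with values in the vertices of $\Delta_{k}$. Set
$$\mu(f)=\E f-\one/k,\qquad z_{i}(f)=\E[xf_{i}(x)],$$
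and let $Z(f)$ be the matrix with columns $z_{i}(f)$. Then $W_{1}(f)=\|Z(f)\|^{2}$ and $\sum_{i}z_{i}(f)=0$.

Unused variables do not affect $S_{\rho}$, so we may take $n\geq k$. The \textbf{standard simplex partition} $h$ is defined almost everywhere by $h_{i}(x)=1_{\{x_{i}=\max_{1\leq j\leq k}x_{j}\}}$. For $y\in\R^{k}$ and $i\neq j$, put
\begin{equation}\label{psi}
\Psi_{i}(y)=\E h_{i}(x+y)=\int_{\R}\varphi(s-y_{i})\prod_{l\neq i}\Phi(s-y_{l})\dd s,\qquad b_{ij}(y)=-\partial_{j}\Psi_{i}(y)>0.
\end{equation}
The Jacobian of $\Psi$ is the graph Laplacian with weights $b_{ij}=b_{ji}$, and $\Psi$ maps $V$ diffeomorphically onto the interior of $\Delta_{k}$ \cite{MN}. The interface between cells $i$ and $j$ of $h(\cdot+y)$ has Gaussian surface area $\sqrt{2}\,b_{ij}(y)$. With $\kappa=kb_{12}(0)$, and identifying $\R^{k}$ with a subspace of $\R^{n}$,
$$Z(h)=\kappa P,\qquad W_{1}(h)=(k-1)\kappa^{2},\qquad\E\max_{1\leq i\leq k}x_{i}=(k-1)\kappa.$$

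\subsection{Main Results}

\begin{theorem}[\textbf{Standard Simplex Conjecture, $k$ Sets}]\label{main}
There is an absolute constant $c_{*}>0$ with the following property. Assume that either
\begin{itemize}
\item[(i)] $k\geq3$ and $\displaystyle-\frac{c_{*}}{\sqrt{k\log^{3}k}}\leq\rho\leq\frac{c_{*}}{k\log^{2}k}$, or
\item[(ii)] $k=3$ and $0<\rho\leq1/2$.
\end{itemize}
Let $n\geq1$ and let $f\colon\R^{n}\to\Delta_{k}$ be measurable. If $\rho>0$ and $\E f=\one/k$, then $S_{\rho}(f)\leq S_{\rho}(h)$. If $\rho<0$, then $S_{\rho}(f)\geq S_{\rho}(h)$, whatever the value of $\E f$.
\end{theorem}

The reduction in \cite[Theorems 1.10 and 7.1]{IM} treats each pair $(k,\rho)$ separately. It therefore yields the following.

\begin{theorem}[\textbf{Plurality is Stablest, $k$ Candidates}]\label{pis}
Conjecture \ref{conj} below holds for all $(k,\rho)$ as in Theorem \ref{main}. In particular, there is $k_{0}$ such that its negative correlation part holds in full for every $k\geq k_{0}$.
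\end{theorem}

Together with \cite{H26}, this settles three candidates for all $|\rho|\leq1/2$. The approximation ratio of the Frieze-Jerrum algorithm is
$$\alpha_{k}=\inf_{-1/(k-1)\leq\rho<1}\frac{k}{k-1}\cdot\frac{1-S_{\rho}(h)}{1-\rho}.$$

\begin{theorem}[\textbf{Sharp Hardness for MAX-$k$-CUT}]\label{hard}
Assume the Unique Games Conjecture. For every $k\geq k_{0}$ and $\epsilon>0$, approximating MAX-$k$-CUT within a factor $\alpha_{k}+\epsilon$ is NP-hard.
\end{theorem}

A proof of the Unique Games Conjecture has been announced \cite{OAIa}; we keep it as a hypothesis. Part (i) of Theorem \ref{main} rests on the next inequality, which holds for every $k$ and all prescribed positive measures.

\begin{theorem}[\textbf{First Moment Inequality}]\label{moment}
Let $f\colon\R^{n}\to\Delta_{k}$ satisfy $\E f=\Psi(y)$. Then
\begin{equation}\label{zon}
\sum_{i=1}^{k}\langle v_{i},z_{i}(f)\rangle\leq\sqrt{2}\sum_{i<j}b_{ij}(y)\|v_{i}-v_{j}\|,\qquad\forall\,v_{1},\ldots,v_{k}\in\R^{n}.
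\end{equation}
In particular, $W_{1}(f)\leq W_{1}(h)$ whenever $\E f=\one/k$.
\end{theorem}

The measure constraint is essential. Without it, maximizing $W_{1}$ is the propeller problem of Khot and Naor, where three planar sectors are optimal for every $k\geq3$ \cite{OAIb,H26b}. This is the obstruction to four sets noted in \cite{H23}.

\subsection{Sketch of Proof of Main Theorem}

By duality, the left side of \eqref{zon} is bounded by a function of the distances $\|v_{i}-v_{j}\|$. If all distances grow at unit speed, the derivative of this function is the Gaussian perimeter of a partition with measures $\E f$. The multi-bubble theorem of Milman and Neeman bounds that perimeter below. In the limit the configuration becomes a regular simplex, and \eqref{zon} follows.

For part (i) we perturb from $\rho=0$, as was done for three sets in \cite{H14}. Inequality \eqref{zon} shows that $W_{1}(h)-W_{1}(f)$ controls the distance from $f$ to a rotation of $h$, with a loss of a factor $k$. That distance controls the terms of higher degree, which suffices when $|\rho|\leq c_{*}/(k\log^{2}k)$. This just misses $\rho=-1/(k-1)$. For negative $\rho$ we remove the factor $k$ from the degree two term, using Mulgund's comparison of Gaussian maxima.

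For part (ii) we use the decomposition into circles of \cite{H23}, which goes back to \cite{HNPTW}. As in \cite{H26}, we prove one estimate for each pair of radii and then bound a radial operator; the Laguerre basis is also used there. We treat the sums and the differences of the arc lengths separately, each with its best quadratic constant. The remaining numerical work consists of a few Gaussian moments.

\subsection{On the Difficulty of Larger Correlations}

We do not prove the full conjectures. For three sets, $\rho>1/2$ and $\rho<-1/2$ remain open. We have not computed $c_{*}$ or $k_{0}$, so Theorem \ref{hard} says nothing about MAX-4-CUT. Every translate of $h$ gives equality in \eqref{zon} for suitable $v_{i}$, whereas nontrivial translates do not optimize $S_{\rho}$ \cite{HMN}. So Theorem \ref{moment} has no direct analogue for $S_{\rho}$.

\subsection{Formal Statement of Plurality is Stablest}

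Let $\omega$ be uniform in $\{1,\ldots,k\}^{n}$. Form $\omega'$ by independently keeping each coordinate with probability $(1+(k-1)\rho)/k$, and otherwise changing it to a uniformly chosen different value. For $F\colon\{1,\ldots,k\}^{n}\to\Delta_{k}$ let $\mathcal{S}_{\rho}(F)=\E\langle F(\omega),F(\omega')\rangle$ and $\mathrm{Inf}_{i}(F)=\sum_{j}\E\,\mathrm{Var}_{\omega_{i}}F_{j}(\omega)$. Let $\mathrm{PLUR}_{k,n}$ output the vertex of $\Delta_{k}$ indexed by the most frequent vote, or $\one/k$ in case of a tie. By the Central Limit Theorem, $\mathcal{S}_{\rho}(\mathrm{PLUR}_{k,n})\to S_{\rho}(h)$ as $n\to\infty$.

\begin{conj}[\textbf{Plurality is Stablest}, {\cite{KKMO,IM}}]\label{conj}
Let $k\geq3$, $-1/(k-1)\leq\rho<1$ and $\epsilon>0$. There is $\tau>0$ such that every $F$ with $\max_{i}\mathrm{Inf}_{i}(F)\leq\tau$ satisfies the following. If $\rho\geq0$ and $\E F=\one/k$, then $\mathcal{S}_{\rho}(F)\leq S_{\rho}(h)+\epsilon$. If $\rho<0$, then $\mathcal{S}_{\rho}(F)\geq S_{\rho}(h)-\epsilon$.
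\end{conj}

\subsection{Results Used in the Proof}

\begin{theorem}[\textbf{Gaussian Multi-Bubble Theorem}, {\cite{MN}}]\label{mn}
In a partition of $\R^{k-1}$ into $k$ polyhedra with Gaussian measures $\Psi(y)$, the interfaces have total Gaussian surface area at least $\sqrt{2}\sum_{i<j}b_{ij}(y)$.
\end{theorem}

\begin{theorem}[\textbf{Comparison of Maxima}, {\cite[Theorem 2.1]{Mul}}]\label{mul}
Let $X\in\R^{k}$ be a centered Gaussian vector with unit variances, whose covariance minus $\one\one^{T}/k$ is positive semidefinite. Then $\max_{i}X_{i}$ is stochastically dominated by the maximum of $k$ independent standard Gaussians.
\end{theorem}

\begin{theorem}[\textbf{Dimension Reduction}, {\cite{HT}}]\label{ht}
For $0<\rho<1$ and $n\geq2$, the maximum of $S_{\rho}$ over partitions of $\R^{n}$ into three sets of measure $1/3$ equals the maximum for $n=2$.
\end{theorem}

We also use hypercontractivity and its reverse \cite{Bor82,OD}. First, $\|T_{r}u\|_{2}\leq\|u\|_{p}$ if $r^{2}\leq p-1\leq1$. Second, for $u,v\geq0$ and $r=|\rho|<1$,
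\begin{equation}\label{hyp}
\|u\|_{1-r}\|v\|_{1-r}\leq(u,T_{\rho}v)\leq\|u\|_{1+r}\|v\|_{1+r}.
\end{equation}

\section{Derivative Estimates}\label{secder}

We fix some conventions for the proof of part (i). Put
$$t=\sqrt{\log k}>1,\qquad\nu=\frac{\rho}{\sqrt{1-\rho^{2}}},\qquad N_{\rho}=\sum_{d\geq1}\rho^{d-1}\Pi_{d},$$
so that
\begin{equation}\label{split}
S_{\rho}(f)=1/k+\|\mu(f)\|^{2}+\rho\,(f,N_{\rho}f).
\end{equation}
We adjoin one more Gaussian coordinate $x_{0}$ and write $|x|_{*}=\max_{0\leq i\leq k}|x_{i}|$. Let $B=C_{0}t$, where $C_{0}\geq2$ will be chosen in Section \ref{secall}, and let $Q=\{|x|_{*}\leq B\}$. The letters $c,C$ denote positive absolute constants that do not depend on $C_{0}$, while $C'$ may depend on $C_{0}$. For $g$ with values in $\Delta_{k}$, define
$$\sigma_{g}(x)=\max_{1\leq i\leq k}x_{i}-\sum_{i=1}^{k}g_{i}(x)x_{i}\geq0,\qquad D(g)=\kappa\,\E\sigma_{g},\qquad D^{*}(g)=\kappa\,\E\big[\sigma_{g}e^{-|x|_{*}^{2}/100}\big].$$
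Since $Z(h)=\kappa P$, we have
\begin{equation}\label{w1}
W_{1}(h)-W_{1}(g)=2D(g)-\|Z(g-h)\|^{2}.
\end{equation}

\begin{lemma}\label{der}
Let $\alpha$ be a multi-index with $|\alpha|\leq3$, and let $m$ be the size of $\{i\}\cup\mathrm{supp}\,\alpha$. Then
\begin{align}
|\partial^{\alpha}\Psi_{i}(y)|&\leq Ct^{|\alpha|}k^{-m}&&\text{if }\|y\|_{\infty}\leq1/t,\label{up}\\
b_{ij}(y)&\geq ctk^{-2}e^{-Ct\|y\|_{\infty}-4\|y\|_{\infty}^{2}}&&\text{for all }y\in\R^{k}.\label{low}
\end{align}
In particular, $ct/k\leq\kappa\leq Ct/k$.
\end{lemma}
\begin{proof}
Differentiate \eqref{psi}. Of the derivatives, $m-1$ turn a factor $\Phi$ into $\varphi$, and each of the others costs at most $C(1+|s|)$. Shift $s$ by $1/t$, so that all arguments lie in $[s-2/t,s]$. Using $\varphi(s)\leq(1+|s|)(1-\Phi(s))$, we get
$$|\partial^{\alpha}\Psi_{i}(y)|\leq C\int_{\R}(1+|s|)^{|\alpha|}e^{8|s|/t}\varphi(s)(1-\Phi(s))^{m-1}\Phi(s)^{k-m}\dd s.$$
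The $m^{th}$ largest of $x_{1},\ldots,x_{k}$ has density $k\binom{k-1}{m-1}\varphi(1-\Phi)^{m-1}\Phi^{k-m}$. So the right side is at most $Ct^{|\alpha|}k^{-m}\E e^{9|x|_{*}/t}$. This expectation is at most $C$ by a union bound, proving \eqref{up}.

Let $1-\Phi(s_{k})=1/k$. Then $0<s_{k}\leq\sqrt{2}t$ and $\varphi(s_{k})\geq ct/k$. We have
$$b_{ij}(y)=\int_{\R}\varphi(s-y_{i})\varphi(s-y_{j})\prod_{l\neq i,j}\Phi(s-y_{l})\dd s.$$
Restrict to $0\leq s-s_{k}-\|y\|_{\infty}\leq1/t$. There the product is at least $1/e$, and each factor $\varphi$ is at least $\varphi(s_{k}+2\|y\|_{\infty}+1/t)$. This gives \eqref{low}.
\end{proof}

\begin{lemma}\label{lin}
Let $g$ take values in $\Delta_{k}$, and let $\Lambda(\rho)=(N_{\rho}h,g-h)$.
\begin{itemize}
\item[(a)] If $g=h$ off $Q$ and $|\rho|\leq1/(2Bt)$, then $|\Lambda'(\rho)|\leq C't^{2}D(g)$ and $|\Lambda''(\rho)|\leq C't^{4}D(g)$.
\item[(b)] If $g=h$ on $Q$ and $|\rho|\leq c$, then $\Lambda(\rho)\leq-cD^{*}(g)$.
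\end{itemize}
\end{lemma}
\begin{proof}
Fix $i\neq j$. For $0\leq s\leq1$, obtain $y^{s}$ from $y$ by multiplying $y_{i}-y_{j}$ by $s$, while fixing $y_{i}+y_{j}$ and the other coordinates. The map $y\mapsto y^{s}$ is linear and contracts $\|\cdot\|_{\infty}$. Since $\Psi_{i}(y^{0})=\Psi_{j}(y^{0})$,
$$\Psi_{i}(y)-\Psi_{j}(y)=(y_{i}-y_{j})\Xi_{ij}(y),\qquad\Xi_{ij}(y)=\frac12\int_{0}^{1}(\partial_{i}-\partial_{j})(\Psi_{i}-\Psi_{j})(y^{s})\dd s.$$
Also $T_{\rho}h(x)=\Psi(\nu x_{1},\ldots,\nu x_{k})$. Therefore
$$\Lambda(\rho)=-\E\sum_{i\neq j}h_{i}g_{j}\,(x_{i}-x_{j})\,\frac{\Xi_{ij}(\nu x_{1},\ldots,\nu x_{k})}{\sqrt{1-\rho^{2}}}.$$
The factors $h_{i}g_{j}(x_{i}-x_{j})$ are nonnegative and sum to $\sigma_{g}$.

In case (a), only $x\in Q$ contributes, and there $|\nu||x|_{*}\leq1/t$. For $p\leq2$, \eqref{up} gives $\sum_{|\alpha|=p}|\partial^{\alpha}\partial_{l}\Psi_{i}|\leq C\kappa t^{p}$ for all $i,l$. So the $p^{th}$ derivative in $\rho$ of the last fraction is at most $C\kappa(Bt)^{p}$ in absolute value.

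In case (b), note that $(\partial_{i}-\partial_{j})(\Psi_{i}-\Psi_{j})$ is a sum of $2k$ of the weights $b_{lm}$. For $|x|_{*}>B$ and $|\rho|\leq c$, \eqref{low} bounds the fraction below by $c\kappa e^{-|x|_{*}^{2}/100}$.
\end{proof}

\section{The First Moment Inequality}

\begin{proof}[Proof of Theorem \ref{moment}]
Let $a=\Psi(y)$ with $y\in V$. For a centered Gaussian vector $\xi\in\R^{k}$, put $\ell_{ij}=\|\xi_{i}-\xi_{j}\|_{2}$ and
$$F(\ell,\lambda)=\E\max_{i}(\xi_{i}+\lambda_{i})-\langle\lambda,a\rangle,\qquad M(\ell)=\min_{\lambda\in V}F(\ell,\lambda).$$
Subtracting $\xi_{k}$ from every coordinate shows that $F$ depends on $\xi$ only through $\ell=(\ell_{ij})_{i<j}$. The minimum exists, since $F\geq\max_{i}\lambda_{i}-\langle\lambda,a\rangle$ and all $a_{i}>0$. The function $M$ is homogeneous of degree one. Taking $\xi_{i}=\langle v_{i},x\rangle$ and using $\sum_{i}f_{i}(\xi_{i}+\lambda_{i})\leq\max_{i}(\xi_{i}+\lambda_{i})$, we get
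\begin{equation}\label{dual}
\sum_{i}\langle v_{i},z_{i}(f)\rangle\leq M(\ell),\qquad\ell_{ij}=\|v_{i}-v_{j}\|.
\end{equation}

Let $\mathcal{U}$ be the open set of edge length vectors of nondegenerate simplices in $\R^{k-1}$. For $\ell\in\mathcal{U}$, realize the $\xi_{i}$ as linear functions on $\R^{k-1}$, and partition $\R^{k-1}$ according to which $\xi_{i}+\lambda_{i}$ is largest. Let $A_{ij}>0$ be the Gaussian areas of the interfaces. On $\mathcal{U}\times\R^{k}$ the function $F$ is smooth, and $\partial F/\partial\lambda_{i}$ is the measure of cell $i$ minus $a_{i}$. Its Hessian in $\lambda$ is the graph Laplacian with weights $A_{ij}/\ell_{ij}$, which is positive definite on $V$. So the minimizing $\lambda$ is smooth in $\ell$, and its cells have measures $a$. The heat equation for Gaussian densities, as in the proof of the Sudakov-Fernique inequality, gives
$$\frac{\partial F}{\partial(\ell_{ij}^{2})}=-\frac12\frac{\partial^{2}F}{\partial\lambda_{i}\partial\lambda_{j}}=\frac{A_{ij}}{2\ell_{ij}}.$$
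Hence $\partial M/\partial\ell_{ij}=A_{ij}$, evaluated at the minimizing $\lambda$. At $\ell=\one$ we may take $\xi_{i}=x_{i}/\sqrt2$ and $\lambda=y/\sqrt2$, so $A_{ij}=\sqrt2\,b_{ij}(y)$. By homogeneity, $M(\one)=\sqrt2\sum_{i<j}b_{ij}(y)$. Theorem \ref{mn} now says that
\begin{equation}\label{flow}
\sum_{i<j}\frac{\partial M}{\partial\ell_{ij}}\geq M(\one)\qquad\text{on }\mathcal{U}.
\end{equation}

Return to $\ell_{ij}=\|v_{i}-v_{j}\|$. Since Euclidean distance has negative type \cite{Sch}, there is a centered Gaussian vector $\xi'$ with $\E(\xi'_{i}-\xi'_{j})^{2}=\ell_{ij}$. Let $\xi''$ be standard Gaussian, with $\xi,\xi',\xi''$ independent. For $s>0$, the vector $\xi+\sqrt{2s}\,\xi'+s\xi''/\sqrt2$ has distances $\ell_{ij}+s$. So $\ell+s\one\in\mathcal{U}$, and $M(\ell+s\one)\to M(\ell)$ as $s\to0$. Integrating \eqref{flow},
$$M(\ell)\leq M(\ell+s\one)-sM(\one)=s\big[M(\one+\ell/s)-M(\one)\big].$$
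As $s\to\infty$, the right side tends to $\sqrt2\sum_{i<j}b_{ij}(y)\ell_{ij}$. With \eqref{dual}, this proves \eqref{zon}.

Finally let $y=0$ and $v_{i}=z_{i}=z_{i}(f)$. Since $\sum_{i<j}\|z_{i}-z_{j}\|^{2}=kW_{1}(f)$, \eqref{zon} and Cauchy-Schwarz give $W_{1}(f)\leq\kappa\sqrt{(k-1)W_{1}(f)}$. That is, $W_{1}(f)\leq W_{1}(h)$.
\end{proof}

The bound $M(\one)\leq F(\one,0)=(k-1)\kappa/\sqrt2$ also shows that
\begin{equation}\label{bsum}
\sum_{i<j}b_{ij}(y)\leq\sum_{i<j}b_{ij}(0).
\end{equation}

\section{Stability Estimates}

By polar decomposition, with $Z=Z(g)$ and $O$ ranging over orthogonal matrices,
$$d(g):=\min_{O}\|Z-OZ(h)\|=\|(Z^{T}Z)^{1/2}-\kappa P\|.$$
So $d(g)$ is a $1$-Lipschitz function of $Z(g)$, and it is unaffected by unused variables.

\begin{lemma}\label{stab}
There are absolute constants $0<c_{1}\leq1$ and $C_{1}$ with the following property. Let $g$ take values in $\Delta_{k}$, with $\|\mu(g)\|_{\infty}\leq c_{1}/k$, and put
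$$\mathcal{E}(g)=W_{1}(h)-W_{1}(g)+C_{1}t^{2}\|\mu(g)\|^{2}.$$
Then $\mathcal{E}(g)\geq0$, and
$$d(g)^{2}\leq Ck\,\mathcal{E}(g),\qquad\sum_{i}\big(\|z_{i}(h)\|-\|z_{i}(g)\|\big)\leq C\mathcal{E}(g)/\kappa.$$
\end{lemma}
\begin{proof}
Write $\mu=\mu(g)$, and define $y(s)\in V$ by $\Psi(y(s))=\one/k+s\mu$ for $0\leq s\leq1$. Then $\sum_{j\neq i}b_{ij}(y(s))(y_{i}'-y_{j}')=\mu_{i}$. As long as $\|y(s)\|_{\infty}\leq1/t$, all weights are at least $c\kappa/k$ by \eqref{low}. Pairing the equation with $y'$ gives $\|y'\|\leq C\|\mu\|/\kappa$. Evaluating it at the largest and smallest coordinates of $y'$ gives $\|y'\|_{\infty}\leq C\|\mu\|_{\infty}/\kappa\leq Cc_{1}/t$. For small $c_{1}$, it follows that $y=y(1)$ satisfies $\|y\|_{\infty}\leq1/t$ and $\|y\|\leq C\|\mu\|/\kappa$.

Let $\theta_{ij}=b_{ij}(y)/b_{ij}(0)-1$. By \eqref{up}, $|\theta_{ij}|\leq Ct(|y_{i}|+|y_{j}|+\|y\|/\sqrt k)$. With \eqref{bsum}, we obtain
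\begin{equation}\label{theta}
\sum_{i<j}\theta_{ij}\leq0,\qquad\sum_{i<j}\theta_{ij}^{2}\leq Ckt^{2}\|\mu\|^{2}/\kappa^{2}.
\end{equation}
Let $z_{i}=z_{i}(g)$ and $\ell_{ij}=\|z_{i}-z_{j}\|/(\sqrt2\kappa)$. With sums over $i<j$, we have $W_{1}(g)=\frac{2\kappa^{2}}{k}\sum\ell_{ij}^{2}$. So \eqref{zon} with $v_{i}=z_{i}$ reads $\sum\ell_{ij}^{2}\leq\sum(1+\theta_{ij})\ell_{ij}$. Therefore
$$\sum(1-\ell_{ij})^{2}=\sum(1-\ell_{ij}^{2})+2\sum(\ell_{ij}^{2}-\ell_{ij})\leq\sum(1-\ell_{ij}^{2})+2\sum\theta_{ij}(\ell_{ij}-1).$$
Using $2\theta(\ell-1)\leq2\theta^{2}+(\ell-1)^{2}/2$ and \eqref{theta}, we get, for a suitable $C_{1}$,
$$\sum(1-\ell_{ij})^{2}\leq2\sum(1-\ell_{ij}^{2})+4\sum\theta_{ij}^{2}\leq k\,\mathcal{E}(g)/\kappa^{2}.$$

For $s>0$ we have $\|z_{i}\|\leq s\E g_{i}+\E(x_{1}-s)_{+}$. Taking $s=\sqrt2t$ gives $\|z_{i}\|\leq C\kappa$, so $\ell_{ij}\leq C$. Let $H$ be the symmetric matrix with zero diagonal and $H_{ij}=1-\ell_{ij}^{2}$. Then
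$$\|H\|^{2}\leq Ck\,\mathcal{E}(g)/\kappa^{2},\qquad Z^{T}Z-\kappa^{2}P=\kappa^{2}PHP.$$
Comparing eigenvalues on $V$ gives $d(g)\leq\kappa\|H\|$, which is the first bound.

Since $H$ has zero diagonal, $(PHP)_{ii}=-\frac2k\sum_{j}H_{ij}+\frac1{k^{2}}\sum_{j,l}H_{jl}$. Hence $\sum_{i}(PHP)_{ii}^{2}\leq9\|H\|^{2}/k$. Put $r=\|z_{i}(h)\|=\kappa\sqrt{1-1/k}$. Then $\|z_{i}\|^{2}-r^{2}=\kappa^{2}(PHP)_{ii}$, so $\sum_{i}(r-\|z_{i}\|)^{2}\leq C\mathcal{E}(g)$. The second bound follows from the identity
\[2r\sum_{i}(r-\|z_{i}\|)=W_{1}(h)-W_{1}(g)+\sum_{i}(r-\|z_{i}\|)^{2}.\qedhere\]
\end{proof}

\section{A Convolution Bound}

The next lemma controls all Hermite degrees of $g-h$ at once.

\begin{lemma}\label{conv}
Let $\eta=1/(4t)$, and let $g$ take values in $\Delta_{k}$.
\begin{itemize}
\item[(a)] If $\|\mu(g)\|_{\infty}\leq1/k$, then $\|T_{\eta}(g-h)\|_{2}^{2}\leq CD(g)$.
\item[(b)] If $g=h$ on $Q$, then $\|T_{\eta}(g-h)\|_{2}^{2}\leq Cke^{-B^{2}/10}D^{*}(g)$.
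\end{itemize}
\end{lemma}
\begin{proof}
Let $Y_{i}=x_{i}-\max_{1\leq j\leq k,\,j\neq i}x_{j}$ and $q=4t^{2}\geq4$. We first prove the following claim. If $|u|\leq1$ and $\E[|u|1_{|Y_{i}|\leq s}]\leq\beta s$ for all $s>0$, then
\begin{equation}\label{trace}
\|T_{\eta}u\|_{2}^{2}\leq C\beta^{1-2/q}\,\E|uY_{i}|.
\end{equation}
Let $\delta=\E|uY_{i}|$. For $s\in2^{\mathbb{Z}}$ put $u_{s}=|u|1_{s/2<|Y_{i}|\leq s}$, so that $\E u_{s}\leq\min(\beta s,2\delta/s)$. Integrating first in the $i^{th}$ coordinate shows that $T_{1/2}u_{s}\leq s$ pointwise. Since $\eta=q^{-1/2}/2$, hypercontractivity gives
$$\|T_{\eta}u_{s}\|_{2}\leq\|T_{1/2}u_{s}\|_{q/(q-1)}\leq s^{1/q}\min(\beta s,2\delta/s)^{1-1/q}.$$
Sum the geometric series over $s\leq\sqrt{\delta/\beta}$ and over $s>\sqrt{\delta/\beta}$. Each is at most $C\beta^{1/2-1/q}\sqrt\delta$, proving \eqref{trace}.

Where $h_{l}=1$, we have $|Y_{l}|\leq|Y_{i}|=x_{l}-x_{i}$ for all $i\neq l$. Hence
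\begin{equation}\label{ysum}
\sum_{i}|g_{i}-h_{i}||Y_{i}|\leq2\sigma_{g}.
\end{equation}

For (a), take $u=g_{i}-h_{i}$. If $s\leq1/t$, then $\mathbb{P}(|Y_{i}|\leq s)\leq Cts/k$, by \eqref{up} applied to $\partial_{i}\Psi_{i}$. If $s>1/t$, then $\E|u|\leq3/k\leq3ts/k$. So we may take $\beta=Ct/k$. Since $k^{2/q}=\sqrt e$, we have $\beta^{1-2/q}\leq C\kappa$. Now sum \eqref{trace} over $i$ and use \eqref{ysum}.

For (b), let $Q_{m}=\{m<|x|_{*}\leq m+1\}$ for $m=B,B+1,\ldots$. Integrating first in $x_{i}$,
$$\mathbb{P}(|x|_{*}>m,\ |Y_{i}|\leq s)\leq Cke^{-m^{2}/2}s\leq Ce^{-m^{2}/4}s.$$
So \eqref{trace} and \eqref{ysum} give
$$\|T_{\eta}[(g-h)1_{Q_{m}}]\|_{2}^{2}\leq Ce^{-m^{2}/8}\E[\sigma_{g}1_{Q_{m}}]\leq Ce^{-m^{2}/10}D^{*}(g)/\kappa.$$
Take square roots and sum over $m$.
\end{proof}

\section{The Degree Two Term}

Bounding $W_{2}(h)-W_{2}(g)$ through $D(g)$ would lose a factor $k$ against $\mathcal{E}(g)$. We avoid this loss by testing $g$ against quadratics adapted to its own moments.

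\begin{lemma}\label{two}
Let $g$ take values in $\Delta_{k}$, be even in $x_{0}$, and equal $h$ off $Q$. If $\|\mu(g)\|_{\infty}\leq c_{1}/k$, then
$$W_{2}(h)-W_{2}(g)\leq C't^{2}\big(\mathcal{E}(g)+D(g)/k\big).$$
\end{lemma}
\begin{proof}
The vectors $z_{i}(g)$ lie in a $(k-1)$-dimensional subspace of $\{x_{0}=0\}$. Choose unit vectors $v_{i}$ in that subspace with $z_{i}(g)=\|z_{i}(g)\|v_{i}$. Put
$$p_{i}=\frac{\langle v_{i},x\rangle^{2}-1}{\sqrt2},\qquad\bar p=\frac1k\sum_{i}p_{i},\qquad m=\sum_{i}\E[g_{i}p_{i}],\qquad X_{i}=\sqrt{1-\frac1k}\,\langle v_{i},x\rangle+\frac{x_{0}}{\sqrt k}.$$
A superscript $0$ denotes the same objects for $h$. Thus $X_{i}^{0}=x_{i}-\frac1k\sum_{j=1}^{k}x_{j}+x_{0}/\sqrt k$. These are independent standard Gaussians, and $h$ selects the largest.

\textbf{Step 1.} The Gram matrix of the $v_{i}$ has trace $k$ and rank at most $k-1$. So
$$\sum_{i}\|p_{i}-\bar p\|_{2}^{2}=k-\frac1k\sum_{i,j}\langle v_{i},v_{j}\rangle^{2}\leq k':=\frac{k(k-2)}{k-1},$$
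with equality for $h$. Since $\sum_{i}\Pi_{2}g_{i}=0$, Cauchy-Schwarz gives $m^{2}\leq k'W_{2}(g)$.

This too is an equality for $h$. Indeed, the quadratic forms on $V$ that are invariant under permutations fixing $i$ are spanned by $\langle v_{i}^{0},x\rangle^{2}$ and $\|x\|^{2}$. By symmetry, $\Pi_{2}h_{i}$ is then a combination of $p_{i}^{0}$ and $\bar p^{0}$ with coefficients independent of $i$. As $\sum_{i}\Pi_{2}h_{i}=0$, it is a fixed multiple of $p_{i}^{0}-\bar p^{0}$.

Evenness in $x_{0}$ and $\sum_{i}g_{i}=1$ give
\begin{equation}\label{sq}
\sum_{i}\E[g_{i}X_{i}^{2}]=1+\sqrt2(1-1/k)m.
\end{equation}
For $h$, the left side is $\E(\max_{i}X_{i}^{0})^{2}\leq Ct^{2}$. Two integrations by parts show that it equals $1+\frac12k(k-1)(k-2)\int\varphi^{3}\Phi^{k-3}$. So $0\leq m^{0}\leq Ct^{2}$, and
\begin{equation}\label{w2}
W_{2}(h)-W_{2}(g)\leq\frac{(m^{0})^{2}-m^{2}}{k'}\leq\frac{Ct^{2}}{k}(m^{0}-m)_{+}.
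\end{equation}

\textbf{Step 2.} Let $\chi(s)=(s-3B)_{+}^{2}$. The function $\Upsilon(s)=6Bs-s^{2}+\chi(s)$ is nondecreasing. By Theorem \ref{mul},
$$\sum_{i}\E[g_{i}\Upsilon(X_{i})]\leq\E\Upsilon(\max_{i}X_{i})\leq\sum_{i}\E[h_{i}\Upsilon(X_{i}^{0})].$$
Rearranging and using \eqref{sq},
\begin{equation}\label{mm}
\begin{aligned}
\sqrt2(1-1/k)(m^{0}-m)&\leq6B\sqrt{1-1/k}\sum_{i}\big(\|z_{i}(h)\|-\|z_{i}(g)\|\big)\\
&\qquad+\sum_{i}\E\big[h_{i}\chi(X_{i}^{0})-g_{i}\chi(X_{i})\big].
\end{aligned}
\end{equation}
The first term on the right is at most $C'k\,\mathcal{E}(g)$ by Lemma \ref{stab}.

On $Q$ we have $\chi(X_{i}^{0})=\chi'(X_{i}^{0})=0$, and off $Q$ we have $g=h$. So convexity of $\chi$ gives
$$h_{i}\chi(X_{i}^{0})-g_{i}\chi(X_{i})\leq\sqrt{1-1/k}\;h_{i}\chi'(X_{i}^{0})\langle v_{i}^{0}-v_{i},x\rangle.$$
By symmetry, the projection of $\E[h_{i}\chi'(X_{i}^{0})x]$ onto $\{x_{0}=0\}$ is $\beta v_{i}^{0}$ for some $\beta$, and $|\beta|\leq\|\chi'(X_{i}^{0})\|_{2}\leq2e^{-9B^{2}/4}\leq k^{-2}$. Also
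$$\langle v_{i}^{0}-v_{i},v_{i}^{0}\rangle=\tfrac12\|v_{i}-v_{i}^{0}\|^{2}\leq2\|z_{i}(g-h)\|^{2}/\|z_{i}(h)\|^{2}.$$
By Lemma \ref{conv}(a), $\|Z(g-h)\|^{2}\leq Ct^{2}D(g)$. So the last sum in \eqref{mm} is at most $Ck^{-2}\kappa^{-2}t^{2}D(g)\leq CD(g)$. Substituting into \eqref{w2} proves the lemma.
\end{proof}

\section{Circular Rearrangement}

This section and the next concern $k=3$. Let $I_{m}=I_{m}(\zeta)$ be the modified Bessel functions at $\zeta>0$, so that $I_{0}\geq I_{1}\geq\cdots>0$ and
$$K(s):=e^{\zeta\cos s}=I_{0}+2\sum_{m\geq1}I_{m}\cos(ms).$$
Put $s_{0}=2\pi/3$ and
$$J(s)=2\sum_{m\geq1}I_{m}\frac{1-\cos(ms)}{m^{2}},\qquad q(\zeta)=\frac1{\pi^{2}}\Big(\frac32\zeta+\frac18\zeta^{3}+\frac{27}4I_{2}\Big).$$

\begin{lemma}\label{jlem}
If $|s|\leq\pi$, and if $s_{1},s_{2},s_{3}\geq0$ sum to $2\pi$, then
$$J(s)\geq\frac12\Big(q(\zeta)+\frac{27\zeta}{14\pi^{2}}\Big)s^{2},\qquad\sum_{i=1}^{3}J(s_{i})\leq3J(s_{0})-\frac{q(\zeta)}2\sum_{i=1}^{3}(s_{i}-s_{0})^{2}.$$
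\end{lemma}
\begin{proof}
\textbf{Step 1.} Since $J''=K-I_{0}$, the function $J'$ is concave on $[0,\pi]$, and it vanishes at both ends. So $J(s)/s^{2}$ and $(J(\pi)-J(\pi-s))/s^{2}$ are nonincreasing on $(0,\pi]$. Hence
\begin{equation}\label{j1}
J(s)\geq J(\pi)s^{2}/\pi^{2}\quad\text{for }|s|\leq\pi,\qquad9J(s_{0})\leq8J(\pi).
\end{equation}

\textbf{Step 2.} Let $q_{1}=3\pi^{-2}(3J(s_{0})-2J(\pi))$. We claim that
$$\Theta(s_{1},s_{2},s_{3}):=\sum_{i}\Big(J(s_{i})+\frac{q_{1}}2(s_{i}-s_{0})^{2}\Big)\leq3J(s_{0}).$$
Equality holds at $(s_{0},s_{0},s_{0})$ and at $(0,\pi,\pi)$. At $(0,0,2\pi)$ the claim is the second inequality of \eqref{j1}. We reduce to these three points.

Let $\pi/2\leq m\leq\pi$ and $0\leq u\leq m$. Then $\sin(m-u)\geq\max(0,\sin(m+u))$ and $K(m-u)\geq K(m+u)$. So $K(m-u)+K(m+u)$ is nondecreasing in $u$, and so is the average of $K$ over $[m-u,m+u]$. Now
$$\frac{\mathrm{d}}{\mathrm{d}u}\Theta(2\pi-2m,m-u,m+u)=\int_{m-u}^{m+u}(K(s)-I_{0}+q_{1})\dd s.$$
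This derivative can change sign only from negative to positive, so the maximum over $u$ is at $u=0$ or $u=m$. Apply this to the two largest $s_{i}$. If $u=m$, one coordinate vanishes, and a second application, with $m=\pi$, leads to $(0,\pi,\pi)$ or $(0,0,2\pi)$.

If $u=0$, the point is $(s_{0}-2v,s_{0}+v,s_{0}+v)$ with $0\leq v\leq\pi/3$. The derivative of $\Theta$ in $v$ is $2\int_{s_{0}-2v}^{s_{0}+v}(K-I_{0}+q_{1})$. The averages of $K$ over $[s_{0}-2v,s_{0}-v]$ and over $[s_{0}-v,s_{0}+v]$ are both nondecreasing in $v$. So the maximum is at $v=0$ or $v=\pi/3$, proving the claim.

\textbf{Step 3.} It remains to show that $q_{1}\geq q$ and $2J(\pi)\geq\pi^{2}q+\frac{27}{14}\zeta$. With $u_{j}=\frac{(\zeta/2)^{2j+1}}{j!(j+1)!}$,
$$I_{1}=\sum_{j\geq0}u_{j},\qquad I_{2}=\sum_{j\geq0}\sqrt{\frac{j+1}{j+2}u_{j}u_{j+1}},\qquad I_{3}=\sum_{j\geq0}\frac{j}{j+2}u_{j},$$
and $\pi^{2}q=3u_{0}+2u_{1}+\frac{27}4I_{2}$. We have $\pi^{2}q_{1}=27\sum_{3\nmid m}I_{m}/m^{2}-24\sum_{m\text{ odd}}I_{m}/m^{2}$. The net coefficient of $I_{m}$ is negative only for $m\equiv3\bmod6$, and each such term with $m\geq9$ is outweighed by the preceding term. So $\pi^{2}q_{1}\geq3I_{1}+\frac{27}4I_{2}-\frac83I_{3}\geq\pi^{2}q$.

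By the AM-GM inequality, the $j^{th}$ term of $\frac{27}4I_{2}$ is at most $au_{j}+bu_{j+1}$ whenever $a,b>0$ and $ab\geq\frac{729}{64}\cdot\frac{j+1}{j+2}$. Take $(a,b)=(\frac87,5)$ for $j=0$, $(\frac97,6)$ for $j=1$, and $(2,6)$ for $j\geq2$. Then
\[\pi^{2}q+\tfrac{27}{14}\zeta\leq8I_{1}+\tfrac27u_{1}\leq8I_{1}+\tfrac89I_{3}\leq2J(\pi).\qedhere\]
\end{proof}

\begin{lemma}[\textbf{Two Circle Inequality}]\label{circ}
For partitions $A=(A_{i})_{i=1}^{3}$ and $A'=(A_{i}')_{i=1}^{3}$ of $\R/2\pi\mathbb{Z}$, let
$$U_{\zeta}(A,A')=\frac1{4\pi^{2}I_{0}}\sum_{i}\int_{A_{i}}\int_{A_{i}'}K(s-s')\dd s'\dd s.$$
Put $\psi_{i}=|A_{i}|/2-\pi/3$ and $\psi_{i}'=|A_{i}'|/2-\pi/3$, and let $A^{0}$ consist of three equal arcs. Then
$$\pi^{2}\big[U_{\zeta}(A,A')-U_{\zeta}(A^{0},A^{0})\big]\leq\langle\psi,\psi'\rangle-\frac{q(\zeta)}{2I_{0}}\big(\|\psi\|^{2}+\|\psi'\|^{2}\big)-\frac{27\zeta}{56\pi^{2}I_{0}}\|\psi-\psi'\|^{2}.$$
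\end{lemma}
\begin{proof}
The kernel $K$ decreases with distance on the circle. By \cite{BT}, each double integral is at most its value for concentric arcs of the same lengths $2a,2a'$. That value is $4I_{0}aa'+2J(a+a')-2J(a-a')$. Sum over $i$ and apply Lemma \ref{jlem}.
\end{proof}

\section{Change of Measure}

Let $R,R'$ be the lengths of two $\rho$-correlated standard Gaussian vectors in $\R^{2}$, and put $\zeta=\rho RR'/(1-\rho^{2})$. Their joint density is
\begin{equation}\label{dens}
\frac{rr'}{1-\rho^{2}}\exp\Big(-\frac{r^{2}+r'^{2}}{2(1-\rho^{2})}\Big)I_{0}\Big(\frac{\rho rr'}{1-\rho^{2}}\Big).
\end{equation}

\begin{lemma}\label{rad}
Let $0<\rho\leq1/2$, and let $\psi\colon(0,\infty)\to\R$ be bounded with $\E\psi(R)=0$. Then
$$\E[\psi(R)\psi(R')]\leq\E\Big[\frac{q(\zeta)}{I_{0}(\zeta)}\psi(R)^{2}\Big]+\frac{27}{56\pi^{2}}\E\Big[\frac{\zeta}{I_{0}(\zeta)}(\psi(R)-\psi(R'))^{2}\Big].$$
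\end{lemma}
\begin{proof}
\textbf{Step 1.} We remove the dependence on $\rho$. Let $L_{j}$ be the $j^{th}$ Laguerre polynomial evaluated at $R^{2}/2$. These form an orthonormal basis of radial functions, and $L_{j}$ has Hermite degree $2j$. So the left side is
$$\sum_{j\geq1}\rho^{2j}(\E\psi L_{j})^{2}\leq4\rho^{2}\sum_{j\geq1}4^{-j}(\E\psi L_{j})^{2}.$$

By \eqref{dens} and termwise integration, the first term on the right is $\E[w(\nu R)\psi^{2}]$, where $\nu=\rho/\sqrt{1-\rho^{2}}$, $w(\tau)=\pi^{-2}e^{-\tau^{2}/2}v(\tau)$, and
$$v(\tau)=\sqrt{\frac\pi2}\Big(\frac32\tau+\frac38\tau^{3}\Big)+\sum_{j\geq1}a_{j}\tau^{2j},\qquad a_{j}=\frac{27}4\cdot\frac{j}{2^{j}(j+1)!}.$$
In the series of $(\frac32+\tau^{2})v-\tau v'$, the only negative coefficient is $-27/32$, at $\tau^{2}$. The coefficients of $\tau$ and $\tau^{3}$ exceed $.9$, so the series is positive. Hence $w(\tau)/\tau^{3/2}$ decreases. Also $\nu^{3/2}/\rho^{2}$ decreases on $(0,1/2]$. Therefore $w(\nu R)\geq4\rho^{2}w(R/\sqrt3)$.

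Let $\widetilde R$ be an independent copy of $R$, and let $G_{\rho}(r)=re^{-\nu^{2}r^{2}/2}$. By \eqref{dens}, the second term is
$$\frac{27\rho}{56\pi^{2}(1-\rho^{2})^{2}}\E\big[G_{\rho}(R)G_{\rho}(\widetilde R)(\psi(R)-\psi(\widetilde R))^{2}\big].$$
We have $G_{\rho}(R)\geq G:=Re^{-R^{2}/6}$ and $\rho(1-\rho^{2})^{2}\leq\frac{16}{25\sqrt5}<\frac{81}{280}$. So this term is at least $4\rho^{2}\cdot\frac5{6\pi^{2}}\big(\E G\cdot\E[G\psi^{2}]-(\E G\psi)^{2}\big)$. It now suffices to prove
\begin{equation}\label{goal}
\frac5{6\pi^{2}}(\E G\psi)^{2}+\sum_{j\geq1}4^{-j}(\E\psi L_{j})^{2}\leq\E\big[\widetilde w(R/\sqrt3)\psi^{2}\big],
\end{equation}
where $\widetilde w(\tau)=\pi^{-2}e^{-\tau^{2}/2}\big(v(\tau)+\frac{15}{16}\sqrt{\pi/2}\,\tau\big)$.

\textbf{Step 2.} Let $p(\tau)=\frac{13}4-\tau+\frac23\tau^{2}$. We show that $1/\widetilde w(\tau)\leq p(\tau)/\tau$, that is,
$$\frac{p(\tau)}{\tau}\Big(v(\tau)+\frac{15}{16}\sqrt{\frac\pi2}\,\tau\Big)\geq\pi^{2}\sum_{j\geq0}\frac{\tau^{2j}}{2^{j}j!}.$$
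Since $p(\tau)/\tau\geq2\sqrt{13/6}-1>5\pi^{2}/27$, for $j\geq4$ the term $a_{j}\tau^{2j}$ of $v$ accounts for the $j^{th}$ term on the right. The difference of the remaining terms is at least
\begin{align*}
&p(\tau)\Big(3.05+\frac{27}{16}\tau+.469\tau^{2}+\frac9{16}\tau^{3}+\frac{27}{256}\tau^{5}\Big)-\pi^{2}\Big(1+\frac{\tau^{2}}2+\frac{\tau^{4}}8+\frac{\tau^{6}}{48}\Big)\\
&\quad\geq\tau(2.43-3.07\tau+.97\tau^{2})+\tau^{3}(1.51-1.49\tau+.368\tau^{2})+\tau^{5}(.349-.312\tau+.07\tau^{2}),
\end{align*}
where the last inequality holds coefficient by coefficient. Each of the three quadratics has negative discriminant, so the sum is positive.

\textbf{Step 3.} By Step 2,
$$\frac1{\widetilde w(R/\sqrt3)}\leq\Omega:=\frac{13\sqrt3}{4R}-1+\frac{2R}{3\sqrt3}.$$
Since $\E\psi=0$, the left side of \eqref{goal} equals $\sum_{j\geq0}(\E\psi\phi_{j})^{2}$, where
$$\phi_{0}=\sqrt{\frac5{6\pi^{2}}}\Big(G-\frac35\Big),\quad\phi_{1}=\frac{1-R^{2}}4,\quad\phi_{2}=\frac14\Big(\frac58-R^{2}+\frac{R^{4}}8\Big),\quad\phi_{j}=2^{-j}L_{j}\ \ (j\geq3).$$
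This sum is at most $\|\Gamma\|_{\mathrm{op}}\,\E[\psi^{2}/\Omega]$, where $\Gamma_{ij}=\E[\Omega\phi_{i}\phi_{j}]$. So it suffices to show $\|\Gamma\|_{\mathrm{op}}\leq1$.

Put $A=\frac{13\sqrt3}4\sqrt{\frac\pi2}=7.0551\ldots$ and $A'=\frac2{3\sqrt3}\sqrt{\frac\pi2}=.4824\ldots$. Gaussian moments give
$$\Gamma_{11}=\frac{2A+10A'-5}{16}<.872,\qquad\Gamma_{22}=\frac{A+5A'-\frac{73}{32}}{32}<.225,\qquad0<\Gamma_{12}=\frac{A-A'-\frac34}{32}<.182.$$
They also give, each with error less than $10^{-4}$,
\begin{gather*}
\E\Omega=6.5375,\qquad\E[\Omega R^{2}]=6.5023,\qquad\E[\Omega G]=3.8408,\\
\E[\Omega GR^{2}]=5.8002,\qquad\E[\Omega G^{2}]=2.9625.
\end{gather*}
Hence $\Gamma_{00}<.06$ and $|\Gamma_{01}|<.144$.

Let $j\geq3$. We use the classical formula $\E[R^{2s}L_{j}]=(-1)^{j}\binom sj\E R^{2s}$ with $s=-\frac12,\frac12,\frac32$. It gives
$$2^{j}\Gamma_{1j}=\frac{\binom{2j}j4^{-j}}{4(2j-1)}\Big(2jA-\frac{2j+6}{2j-3}A'\Big)\in\Big[0,\frac{3A}{32}\Big]\subseteq[0,.662].$$
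As a function of $r$, $F=L_{j}^{2}e^{-r^{2}/2}$ satisfies the classical bound $0\leq F\leq1$, and $\int_{0}^{\infty}Fr\dd r=1$. So $\E[L_{j}^{2}/R]=\int_{0}^{\infty}F\dd r\leq\sqrt2$. Also $\E[RL_{j}^{2}]\leq(\E[R^{2}L_{j}^{2}])^{1/2}=\sqrt{4j+2}$. Hence $\Gamma_{jj}\leq4^{-j}(7+j/2)$. Altogether,
$$\sum_{j\neq1}\Gamma_{jj}<.06+.225+\frac{13}{72}<.47,\qquad\sum_{j\neq1}\Gamma_{1j}^{2}<.144^{2}+.182^{2}+\frac{.662^{2}}{48}<.064.$$
Separate the index $1$ from the others, and bound the remaining positive semidefinite block by its trace. Then $\|\Gamma\|_{\mathrm{op}}$ is at most the largest eigenvalue of
$$\begin{pmatrix}.872&\sqrt{.064}\\ \sqrt{.064}&.47\end{pmatrix}.$$
This is less than $1$, since $.128\cdot.53>.064$.
\end{proof}

\section{Proof of Main Theorem: Any Number of Sets}\label{secall}

\begin{proof}[Proof of Theorem \ref{main}(i)]
We first prove, for both signs of $\rho$, that
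\begin{equation}\label{key}
\|\mu(f)\|_{\infty}\leq\frac{c_{1}}{2k}\qquad\Longrightarrow\qquad(f,N_{\rho}f)\leq(h,N_{\rho}h)+2C_{1}t^{2}\|\mu(f)\|^{2}.
\end{equation}
We will choose $C_{0}$ large and then $c_{*}<1$ small. Since $|\rho|\leq c_{*}/t^{2}$, we may assume that $|\rho|\leq\eta^{2}$ and that Lemma \ref{lin} applies.

Apply an orthogonal map to $f$ so that $\|Z(f-h)\|=d(f)$, and then adjoin the unused coordinate $x_{0}$. Let
$$u=(f-h)1_{Q},\qquad u^{*}=(f-h)1_{Q^{c}},\qquad g=h+u,\qquad D=D(g),\qquad D^{*}=D^{*}(h+u^{*}).$$
Both $g$ and $h+u^{*}$ take values in $\Delta_{k}$, and $g$ is even in $x_{0}$. For large $C_{0}$ we have $\mathbb{P}(Q^{c})\leq c_{1}/(2k)$, so $\|\mu(g)\|_{\infty}\leq c_{1}/k$. Write $\mathcal{E}=\mathcal{E}(g)\geq0$. By Lemma \ref{conv},
\begin{equation}\label{both}
\|T_{\eta}u\|_{2}^{2}\leq CD,\qquad\|T_{\eta}u^{*}\|_{2}^{2}\leq\epsilon^{2}D^{*},\qquad\text{where }\epsilon^{2}=Ck^{1-C_{0}^{2}/10}\leq1.
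\end{equation}

\textbf{Step 1.} We remove the part outside $Q$. Since $|\rho|\leq\eta^{2}$, we have $|(N_{\rho}v,v')|\leq\eta^{-2}\|T_{\eta}v\|_{2}\|T_{\eta}v'\|_{2}$ for all $v,v'$. By Lemma \ref{lin}(b) and \eqref{both},
\begin{equation}\label{s1}
(f,N_{\rho}f)-(g,N_{\rho}g)=2(N_{\rho}h,u^{*})+(N_{\rho}(2u+u^{*}),u^{*})\leq-cD^{*}+Ct^{2}\epsilon(D+D^{*}).
\end{equation}

\textbf{Step 2.} We bound $\mathcal{E}$ below. By the choice of orthogonal map,
$$\|Z(u)\|\leq d(f)+\|Z(u^{*})\|\leq d(g)+2\|Z(u^{*})\|.$$
So \eqref{w1}, Lemma \ref{stab} and \eqref{both} give $2D\leq Ck\,\mathcal{E}+Ct^{2}\epsilon D^{*}$. Hence
\begin{equation}\label{s2}
\mathcal{E}\geq cD/k-Ct^{2}\epsilon D^{*}.
\end{equation}

\textbf{Step 3.} We bound the higher degrees. Write $(g,N_{\rho}g)-(h,N_{\rho}h)=2\Lambda(\rho)+(u,N_{\rho}u)$, with $\Lambda$ as in Lemma \ref{lin}(a). By \eqref{both}, $\sum_{d\geq3}|\rho|^{d-1}\|\Pi_{d}u\|_{2}^{2}\leq C\rho^{2}t^{6}D$. So Taylor's formula for $\Lambda$ gives
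$$(g,N_{\rho}g)-(h,N_{\rho}h)\leq W_{1}(g)-W_{1}(h)+\rho\big(W_{2}(g)-W_{2}(h)\big)+C'\rho^{2}t^{6}D.$$
For either sign of $\rho$, we have $\rho^{2}t^{6}\leq c_{*}/k$. If $\rho>0$, then $\rho t^{4}\leq c_{*}/k$ and
$$W_{2}(g)-W_{2}(h)=2\Lambda'(0)+\|\Pi_{2}u\|_{2}^{2}\leq C't^{4}D.$$
If $\rho<0$, we use Lemma \ref{two} and $|\rho|t^{2}\leq c_{*}$. In both cases,
\begin{equation}\label{s3}
(g,N_{\rho}g)-(h,N_{\rho}h)\leq-\mathcal{E}+C_{1}t^{2}\|\mu(g)\|^{2}+C'c_{*}(\mathcal{E}+D/k).
\end{equation}

By \eqref{both}, $\|\mu(g)\|^{2}\leq2\|\mu(f)\|^{2}+2\epsilon D^{*}$. If $C'c_{*}\leq1/2$, then \eqref{s1}, \eqref{s2} and \eqref{s3} combine to give
$$(f,N_{\rho}f)-(h,N_{\rho}h)\leq2C_{1}t^{2}\|\mu(f)\|^{2}-\big(c-Ckt^{2}\epsilon-C'c_{*}\big)(D/k+D^{*}).$$
Choose $C_{0}$ so that $Ckt^{2}\epsilon\leq c/4$ for all $k\geq3$, and then $c_{*}$ so that $C'c_{*}\leq c/4$. This proves \eqref{key}. For $\rho>0$ we have $\mu(f)=0$, and the theorem follows from \eqref{split}.

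\textbf{Step 4.} Let $\rho=-r<0$. The set of functions $\R^{n}\to\Delta_{k}$ is weakly compact in $L^{2}$, and $T_{\rho}$ is a compact operator. So we may assume that $f$ minimizes $S_{\rho}$. Let $a=\E f$, let $a_{i}$ be its largest coordinate, and let $j\neq i$. Replacing $(f_{i},f_{j})$ by $((1-s)f_{i},f_{j}+sf_{i})$ and differentiating at $s=0$ gives $(f_{i},T_{\rho}f_{i})\leq(f_{i},T_{\rho}f_{j})$. By \eqref{hyp},
$$a_{i}^{2/(1-r)}\leq(a_{i}a_{j})^{1/(1+r)}.$$
Since $a_{i}\geq1/k$ and $r\leq1/2$, we get $a_{j}/a_{i}\geq a_{i}^{4r/(1-r)}\geq e^{-8rt^{2}}\geq e^{-8c_{*}}$. For small $c_{*}$, the hypothesis of \eqref{key} therefore holds. By \eqref{split},
\[S_{\rho}(f)-S_{\rho}(h)\geq(1-2C_{1}rt^{2})\|\mu(f)\|^{2}\geq0.\qedhere\]
\end{proof}

\section{Proof of Main Theorem: Three Sets}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Any $f\colon\R^{n}\to\Delta_{3}$ is the average over one extra coordinate of a partition of $\R^{n+1}$. Averaging does not increase any $W_{d}$. So we may assume that $f$ is a partition and, by Theorem \ref{ht}, that it partitions $\R^{2}$.

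Let $A(r)$ be the partition of angles induced by $f$ on the circle of radius $r$, and let $\psi_{i}(r)=|A_{i}(r)|/2-\pi/3$. Since $\E f=\one/3$, we have $\E\psi_{i}(R)=0$. Given $R$ and $R'$, the angles $s,s'$ of two $\rho$-correlated Gaussian vectors have density $K(s-s')/(4\pi^{2}I_{0})$. Also, the partition $h$ restricted to the plane $V$ consists of three equal sectors. Therefore
$$S_{\rho}(f)-S_{\rho}(h)=\E\big[U_{\zeta}(A(R),A(R'))-U_{\zeta}(A^{0},A^{0})\big].$$
Apply Lemma \ref{circ}, use the symmetry between $R$ and $R'$, and then apply Lemma \ref{rad} to each $\psi_{i}$. The right side is at most zero.
\end{proof}

\section{Proof of Unique Games Hardness}

\begin{proof}[Proof of Theorem \ref{hard}]
Choose $k_{0}$ so that $1/(k-1)\leq c_{*}(k\log^{3}k)^{-1/2}$ for all $k\geq k_{0}$. Fix $k\geq k_{0}$ and $-1/(k-1)\leq\rho<0$. By \cite[Appendix A]{IM}, under the Unique Games Conjecture it is NP-hard to approximate MAX-$k$-CUT within any factor larger than
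$$\frac{k}{k-1}\cdot\frac{1-\inf_{f}S_{\rho}(f)}{1-\rho},$$
where the infimum runs over all $n$ and all $f\colon\R^{n}\to\Delta_{k}$. By Theorem \ref{main}(i), this infimum is $S_{\rho}(h)$.

It remains to check that negative $\rho$ suffice in the definition of $\alpha_{k}$. For $\rho\geq0$, the Hermite expansion gives $S_{\rho}(h)\leq1/k+\rho(1-1/k)$. So the ratio defining $\alpha_{k}$ is at least $1$ there, while it tends to $1$ as $\rho\to0^{-}$. Thus $\alpha_{k}$ is the infimum over $-1/(k-1)\leq\rho<0$, and the theorem follows.
\end{proof}

\begin{thebibliography}{HNPTW21}

\bibitem[BT76]{BT} A. Baernstein II and B. A. Taylor, \emph{Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space}, Duke Math. J. 43 (1976).

\bibitem[Bor82]{Bor82} C. Borell, \emph{Positivity improving operators and hypercontractivity}, Math. Z. 180 (1982).

\bibitem[Bor85]{Bor85} C. Borell, \emph{Geometric bounds on the Ornstein-Uhlenbeck velocity process}, Z. Wahrsch. Verw. Gebiete 70 (1985).

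\bibitem[FJ97]{FJ} A. Frieze and M. Jerrum, \emph{Improved approximation algorithms for MAX $k$-CUT and MAX BISECTION}, Algorithmica 18 (1997).

\bibitem[Hei14]{H14} S. Heilman, \emph{Euclidean partitions optimizing noise stability}, Electron. J. Probab. 19 (2014).

\bibitem[Hei23]{H23} S. Heilman, \emph{Three candidate plurality is stablest for correlations at most 1/10}, arXiv:2306.03312.

\bibitem[Hei26a]{H26} S. Heilman, \emph{Sharp hardness for MAX-3-CUT and Quantum MAX-CUT}, arXiv:2608.00333.

\bibitem[Hei26b]{H26b} S. Heilman, \emph{On the propeller conjecture}, arXiv:2610.32158.

\bibitem[HMN16]{HMN} S. Heilman, E. Mossel and J. Neeman, \emph{Standard simplices and pluralities are not the most noise stable}, Israel J. Math. 213 (2016).

\bibitem[HT21]{HT} S. Heilman and A. Tarter, \emph{Three candidate plurality is stablest for small correlations}, Forum Math. Sigma 9 (2021); arXiv:2011.05583.

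\bibitem[HNPTW21]{HNPTW} Y. Hwang, J. Neeman, O. Parekh, K. Thompson and J. Wright, \emph{Unique Games hardness of Quantum Max-Cut, and a conjectured vector-valued Borell's inequality}, arXiv:2111.01254.

\bibitem[IM12]{IM} M. Isaksson and E. Mossel, \emph{Maximally stable Gaussian partitions with discrete applications}, Israel J. Math. 189 (2012); arXiv:0903.3362.

\bibitem[KKMO07]{KKMO} S. Khot, G. Kindler, E. Mossel and R. O'Donnell, \emph{Optimal inapproximability results for MAX-CUT and other 2-variable CSPs?}, SIAM J. Comput. 37 (2007).

\bibitem[MN22]{MN} E. Milman and J. Neeman, \emph{The Gaussian double-bubble and multi-bubble conjectures}, Ann. of Math. 195 (2022).

\bibitem[MOO10]{MOO} E. Mossel, R. O'Donnell and K. Oleszkiewicz, \emph{Noise stability of functions with low influences: invariance and optimality}, Ann. of Math. 171 (2010).

\bibitem[Mul26]{Mul} A. Mulgund, \emph{Stochastic domination of Gaussian maxima: a resolution of the Weak Simplex Conjecture}, arXiv:2607.14087.

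\bibitem[O'D14]{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.

\bibitem[Ope26a]{OAIa} OpenAI, \emph{The Unique Games Theorem}, preprint, github.com/openai/math, 2026.

\bibitem[Ope26b]{OAIb} OpenAI, \emph{The Gaussian propeller bound in every dimension}, preprint, github.com/openai/math, 2026.

\bibitem[Sch38]{Sch} I. J. Schoenberg, \emph{Metric spaces and positive definite functions}, Trans. Amer. Math. Soc. 44 (1938).

\end{thebibliography}

\end{document}
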